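\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\epsilon}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\vth}{\vartheta}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\Ga}{\Gamma}
\newcommand{\lag}{\langle}
\newcommand{\rag}{\rangle}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CI}{\mathcal{I}}
\newcommand{\CJ}{\mathcal{J}}
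\newcommand{\CK}{\mathcal{K}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\Fe}{\mathbf{e}}
\newcommand{\FP}{\mathbf{P}}
\newcommand{\Fx}{\mathbf{x}}
\newcommand{\fin}{f_{\rm in}}
\newcommand{\adm}{\mathrm{adm}}

\begin{document}

\title[Kinetic Couette flow at high Reynolds number]{The 3D kinetic Couette flow at high Reynolds number: enhanced dissipation and a stability threshold for the Boltzmann equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the hard-sphere Boltzmann equation near the 3D Couette flow in a box with Lees--Edwards boundary conditions. The Knudsen number is small, the Reynolds number $R$ is arbitrarily large, and the Mach number $M$ is only required to be bounded, so it may be fixed and supersonic. We prove that the flow is nonlinearly stable under perturbations of size $cMR^{-2}$. For the part of the perturbation that depends on the streamwise variable, size $cMR^{-3/2}$ suffices, and this part undergoes enhanced dissipation on the time scale $R^{1/3}$ as well as inviscid damping. Streamwise rolls are amplified by a factor of order $R$, and this factor is attained. The proof combines (i) a kinetic potential vorticity, whose equation is closed accurately enough to control the Burnett stresses, (ii) a Lyapunov functional for each sheared Fourier mode that is uniform in all parameters, and (iii) a normal form that removes the forcing of rolls by acoustic waves.
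\end{abstract}

\subjclass[2020]{35Q20, 35B35, 76E05}
\keywords{Boltzmann equation, kinetic Couette flow, transition threshold, enhanced dissipation, inviscid damping, lift-up effect}
\maketitle
\tableofcontents

\section{Introduction}

A gas sheared at a constant rate is among the simplest systems that stay away from equilibrium under the Boltzmann dynamics, cf.~\cite{GaSa}. The corresponding fluid motion, the Couette flow, is the basic test case in hydrodynamic stability. For the 3D incompressible Navier--Stokes equations at a large Reynolds number $R$, its perturbations are governed by the following effects, cf.~\cite{BGM,TTRD}.
\begin{itemize}
\item Perturbations that vary in the streamwise direction are mixed by the shear. They are dissipated on the time scale $R^{1/3}$ instead of $R$ (\emph{enhanced dissipation}), and their velocity across the flow decays even before viscosity acts (\emph{inviscid damping}).
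\item Streamwise independent vortices, called rolls, are not mixed. They generate streaks that are $R$ times larger than themselves (\emph{lift-up effect}).
\end{itemize}
Because of this amplification, the admissible size of a perturbation shrinks as $R$ grows. The transition threshold problem asks for exponents $\gamma$ such that perturbations of relative size $R^{-\gamma}$ are stable.

At the kinetic level, Duan, Liu, Strain and Yang \cite{DLSY} constructed the 3D Couette flow in a channel and proved its stability uniformly in the Knudsen number. Their Reynolds number is small, so none of the above effects is present. They proposed the task of developing the fluid stability theory for the Boltzmann equation. This cannot be done through a hydrodynamic limit at fixed $R$. The Mach, Knudsen and Reynolds numbers are linked by von K\'arm\'an's relation $R=M/\eps$. For a gas with a given Mach number, the continuum limit $\eps\to0$ is therefore itself the limit $R\to\infty$, and small kinetic corrections are subject to the same large amplification as any other perturbation.

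In this paper we prove a stability theorem with an explicit threshold exponent in the whole range $\eps\le M\le M_0$, where $M_0$ is arbitrary, and we establish the three effects for the nonlinear Boltzmann equation. We know of no earlier result of this kind for a kinetic shear flow.

\subsection{Problem}
We consider
\begin{equation}\label{be}
\pa_\tau\widetilde F+\tilde v\cdot\na_\Fx\widetilde F=\frac1\eps Q(\widetilde F,\widetilde F),\qquad \tau>0,\ \Fx=(x,y,z)\in\R^3,\ \tilde v\in\R^3,
\end{equation}
with the hard-sphere collision operator
\[
Q(f,g)=Q^+(f,g)-Q^-(f,g)=\int_{\R^3\times\mathbb S^2}|v-v_*|\{f(v_*')g(v')-f(v_*)g(v)\}\frac{d\si}{4\pi}\,dv_*,
\]
where $v',v_*'=\frac12(v+v_*)\pm\frac12|v-v_*|\si$. The Couette velocity field is $Mze_x$, and
\[
R=M/\eps
\]
is the Reynolds number. We impose the Lees--Edwards boundary conditions \cite{LE}: at fixed peculiar velocity $\tilde v-Mze_x$, the function $\widetilde F$ is $2\pi$-periodic in each of $x-M\tau z$, $y$ and $z$. The initial condition is
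\begin{equation}\label{id}
\widetilde F(0,\Fx,\tilde v)=(\mu+\fin)(\Fx,\tilde v-Mze_x)\ge0,\qquad \mu(v)=(2\pi)^{-3/2}e^{-|v|^2/2},
\end{equation}
where $\fin$ is defined on $\T^3\times\R^3$, $\T=\R/2\pi\Z$. The units and the frame are fixed by
\begin{equation}\label{norm}
\int_{\T^3\times\R^3}(1,v,|v|^2)\fin\,d\Fx\,dv=0.
\end{equation}
For $\fin=0$ the solution depends only on $\tau$ and $\tilde v-Mze_x$. This is the kinetic Couette flow, also called uniform shear flow. It is not Maxwellian, and viscous heating makes its temperature grow without bound.

\subsection{Reformulation}
Let $T(\tau)$ be the spatial mean of $\frac13\int|\tilde v-Mze_x|^2\widetilde F\,d\tilde v$, so that $T(0)=1$. We introduce the strain $\vth$, the sheared coordinate $X$, and thermal units:
\[
\vth=M\tau,\quad X=x-\vth z,\quad v=\frac{\tilde v-Mze_x}{\sqrt T},\quad t=\int_0^\tau\sqrt T\,d\tau',\quad F=T^{3/2}\widetilde F.
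\]
Then $F$ is a function of $(t,X,y,z,v)\in\R_+\times\T^3\times\R^3$, and
\begin{equation}\label{F-eq}
\pa_tF+v\cdot\na^\vth F+\CT F=\frac1\eps Q(F,F),\qquad \CT F=-av_z\pa_{v_x}F-b\,\na_v\cdot(vF).
\end{equation}
Here $\na^\vth=(\pa_X,\pa_y,\pa_z-\vth\pa_X)$, $a=M/\sqrt T$ and $b=\dot T/(2T)$, and a dot means $d/dt$. Let $G(t,v)$ be the mean of $F$ over $\T^3$. It has the same mass, momentum and energy as $\mu$ at all times. Hence
\begin{equation}\label{ab}
\dot\vth=a,\qquad\dot a=-ab,\qquad b=-\frac a3\int v_xv_zG\,dv,\qquad a(0)=M.
\end{equation}
We expand
\[
F=G+\sum_{n\ne0}f_n(t,v)e^{in\cdot(X,y,z)},\qquad n=(k,n_y,n_z)\in\Z^3,\qquad \xi=(k,n_y,n_z-\vth k).
\]
Note that $|\xi|\ge1$. Put $\CB(f,g)=Q(f,g)+Q(g,f)$ and $\CL f=-\CB(\mu,f)$. Then \eqref{F-eq} splits into the \emph{homogeneous problem}
\begin{equation}\label{G-eq}
\dot G+\CT G=\frac1\eps\{Q(G,G)+S_0\}
\end{equation}
and, for $n\neq0$, the \emph{linearized problem}
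\begin{equation}\label{f-eq}
\dot f_n+iv\cdot\xi f_n+\CT f_n+\frac1\eps\CL f_n=\frac1\eps\{\CB(G-\mu,f_n)+S_n\}.
\end{equation}
These are coupled through
\[
S_n=\sum_{n'+n''=n,\ n',n''\ne0}Q(f_{n'},f_{n''}).
\]

\subsection{Main results}
Fix a large number $m$, specified in Appendix \ref{app}. For a function $f$ on $\T^3\times\R^3$ with Fourier coefficients $f_n$, set
\[
\|f_n\|=\|\lag v\rag^mf_n\|_{L^2_v},\qquad\|f\|_{\CA^s}=\sum_n\lag n\rag^s\|f_n\|.
\]
We use the same notation for functions of the space variables alone. Let $f^0$ be the average of $f$ in $X$ and let $f^{\ne}=f-f^0$. Let $u=\int vF\,dv$, and let $\mathbb P$ be the Leray projection associated with $\na^\vth$. The initial rolls are $u^{\rm roll}_{\rm in}=\mathbb P(0,u_y^0,u^0_z)|_{t=0}$. We measure the data by
\[
\de_0=\|\fin^0\|_{\CA^6}+R\|u^{\rm roll}_{\rm in}\|_{\CA^4},\qquad\de_{\ne}=\|\fin^{\ne}\|_{\CA^5}.
\]

\begin{theorem}[Stability at high Reynolds number]\label{main}
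For every $M_0>0$ there are positive constants $\eps_0,c_0,c,C$ with the following property. Let $0<\eps\le\eps_0$ and $\eps\le M\le M_0$. Suppose that \eqref{id} and \eqref{norm} hold and that
\begin{equation}\label{small}
\de_0+R^{1/2}\de_{\ne}\le c_0MR^{-1}.
\end{equation}
Then \eqref{be} has a global non-negative solution with this datum, unique in the class \eqref{class} below, and the following hold for all $\vth=M\tau\ge0$.
\begin{itemize}
\item \emph{Enhanced dissipation:}
\begin{equation}\label{ed}
\|F^{\ne}\|_{\CA^3}\le C\de_{\ne}\lag\vth\rag^{1/2}e^{-cR^{-1/3}\vth}.
\end{equation}
\item \emph{Inviscid damping:}
\begin{equation}\label{invd}
\|(\mathbb Pu^{\ne})_z\|_{L^\infty}\le C\de_{\ne}\lag\vth\rag^{-3/2}e^{-cR^{-1/3}\vth}.
\end{equation}
\item \emph{Decay of the streamwise independent part:}
\begin{equation}\label{streak}
\|F^0-G\|_{\CA^4}\le C(\de_0+\eps^{-1}R\de_{\ne}^2)e^{-cR^{-1}\vth}.
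\end{equation}
\item \emph{Viscous heating:} $\|G-\mu\|\le C\eps$, $\|G-\mu\|\to0$ as $\tau\to\infty$, and
\begin{equation}\label{heat}
\sqrt{T(\tau)}=(1+O(\eps))\Big(1+\frac\eta3\eps M^2\tau\Big)
\end{equation}
uniformly in $\tau$, where $\eta>0$ is the viscosity coefficient \eqref{eta}.
\end{itemize}
\end{theorem}

The second result shows that the factor $R$ in $\de_0$ cannot be removed from \eqref{streak}.

\begin{theorem}[Lift-up effect]\label{lift}
After $\eps_0$ and $c_0$ are decreased, the following also holds. Let $0<\de\le c_0MR^{-2}$, and let $\mu+\fin$ be the Maxwellian with density $1$, velocity $(0,0,\de\cos y)$ and temperature $1-\de^2/6$. Then $\|\fin\|_{\CA^6}\le C\de$, and
\[
cR\de\le\sup_{t\ge0}\|F-G\|_{\CA^4}\le CR\de.
\]
\end{theorem}

\begin{remark}
Condition \eqref{small} holds whenever $\|\fin\|_{\CA^6}\le c_0'MR^{-2}$. Since $M$ is the speed of the Couette flow, the threshold exponent is at most $2$. Only the rolls are restricted to this size. The streamwise dependent part may have relative size $R^{-3/2}$, which is the exponent of \cite{BGM} for incompressible fluids, and the rest may have relative size $R^{-1}$. The data need not be well prepared: acoustic waves and initial layers are allowed.
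\end{remark}

\begin{remark}
The constants do not depend on $\eps$, $M$ or $R$. For fixed $M$, Theorem \ref{main} describes the limit $\eps\to0$, $R\to\infty$ for all times. For $M=\alpha\eps$ it covers the diffusive scaling of \cite{DLSY}, with any $\alpha=R\in[1,M_0/\eps]$.
\end{remark}

\begin{remark}
We do not claim that the exponent $2$ is optimal. The incompressible theory \cite{TTRD,WZ} suggests the value $1$. Our method stops when the streaks reach the size $\eps$, and by Theorem \ref{lift} rolls of relative size $R^{-2}$ do produce such streaks. Also, unlike \cite{DLSY}, we do not treat solid walls.
\end{remark}

\subsection{Literature review}
We recall the results closest to ours.
\begin{itemize}
\item For incompressible fluids, nonlinear inviscid damping and enhanced dissipation near the 2D Couette flow were proved in \cite{BM,BMV}. In 3D, Bedrossian--Germain--Masmoudi \cite{BGM} obtained the exponent $3/2$ in Sobolev spaces. Wei--Zhang \cite{WZ} improved it to $1$, and Chen--Wei--Zhang \cite{CWZ} treated a channel with no-slip walls.
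\item For isentropic compressible fluids, Antonelli--Dolce--Marcati \cite{ADM} analyzed the 2D linearized problem. They proved the growth $\lag\vth\rag^{1/2}$ of acoustic waves and the inviscid damping rate $\lag\vth\rag^{-3/2}$, which are the rates in \eqref{ed} and \eqref{invd}. See \cite{ZZZ} for the 3D linearized problem and \cite{HLX} for a nonlinear threshold in 2D.
\item For the Boltzmann equation between plates, the Couette flow was constructed and shown to be stable for small shear in \cite{DLY} at fixed Knudsen number, and in \cite{DLSY} in the diffusive limit. Non-isothermal plates are treated in \cite{CZ1}, and rotating cylinders in \cite{DWW}.
\item For uniform shear flow, existence goes back to Cercignani \cite{Cer}. Self-similar profiles for Maxwell molecules were constructed for small shear in \cite{JNV,DL1}, and \cite{DL1} proves their stability under spatially inhomogeneous perturbations. For hard potentials, the heating law in \eqref{heat} was justified for spatially homogeneous solutions in \cite{DL2,Kep}. Recent stability results for related sheared kinetic flows include \cite{CZ2,LPZ}.
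\item Enhanced dissipation for the Boltzmann equation was proved in \cite{BCD} near a global Maxwellian for \emph{large} Knudsen number. It is caused there by free transport, not by a macroscopic shear.
\end{itemize}
To our knowledge, none of these kinetic works gives estimates for a shear flow as $R\to\infty$.

\subsection{Strategies of the proof}
The main points are as follows.
\begin{itemize}
\item \emph{The feedback loop.} Take $M\sim1$ and $k=0$. A roll of size $\de$ creates a streak and a temperature variation of size $\de/\eps$. A term of order $\eps$ coupling these back to the roll would be amplified by a further factor $1/\eps$, and would destroy the estimate. Even the Burnett stresses, of order $\eps^2$, give a loop gain of order one. So the Boltzmann equation cannot simply be treated as a small perturbation of the Navier--Stokes system. In Lemma \ref{V-lem} we show that isotropy cancels the terms of order $\eps$. The remaining ones exceed the dissipation only while $|\xi|\lesssim a(t)$. Viscous heating makes $a(t)$ decrease, so their total effect is bounded. This is why $M_0$ can be arbitrary.
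\item \emph{Mode-by-mode estimates.} We use the potential vorticity as an unknown, as in \cite{ADM,ZZZ}, and add a microscopic correction to it. We combine this with time-integrable multipliers in the spirit of \cite{BGM} and with Kawashima's compensating function \cite{Kaw}. The velocity growth due to the shear force is handled by Caflisch's decomposition \cite{Caf} in the form used in \cite{DL1,DL2,DLSY}. The modes are summed in the Wiener algebra, as in \cite{DLSS,DLSY}.
\item \emph{Nonlinear structure.} The linear estimate alone gives the exponent $3$. To reach $2$ we show that products of two amplified quantities do not force the rolls. For streaks this follows from the form of the Reynolds stress. For acoustic waves the forcing is a time derivative, as in the work of Lions--Masmoudi \cite{LM} on the incompressible limit.
\end{itemize}

\subsection{Notations}
\begin{itemize}
\item The constants $c,C$, and those implied by $\lesssim$, $\asymp$ and $O(\cdot)$, depend only on $M_0$ and $m$. We often use $R\ge1$ and $\eps R\le M_0$. The real part is $\Re$.
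\item The norm and inner product of $L^2_v$ are $|\cdot|_2$ and $(\cdot,\cdot)$. We write $\CL=\nu-\CK$, where $\nu=\int|v-v_*|\mu(v_*)dv_*\asymp\lag v\rag$. We put $|g|_\nu=|\nu^{1/2}g|_2$ and $\|f\|_\pm=\|\nu^{\pm1/2}f\|$.
\item Let $Lg=\mu^{-1/2}\CL(\sqrt\mu g)$, let $\FP$ be the orthogonal projection onto $\ker L$, and let $g^\perp=g-\FP g$. It is classical that $L$ is self-adjoint, $\nu-L$ is compact, and $(Lg,g)\ge c|g^\perp|_\nu^2$; see \cite{Gla}.
\item For a function $f$ with $\|f\|<\infty$, define
\begin{gather*}
U=(\rho,u,\theta)=\int\big(1,v,\tfrac13|v|^2-1\big)f\,dv,\qquad p=\rho+\theta,\\
Pf=\{\rho+u\cdot v+\tfrac12(|v|^2-3)\theta\}\mu,\qquad f^\perp=f-Pf,\\
\Pi=\int Af\,dv,\quad A=v\otimes v-\tfrac13|v|^2I,\qquad q=\int\tfrac12(|v|^2-5)vf\,dv.
\end{gather*}
Then $|\Pi|+|q|\lesssim\|f^\perp\|$.
\item Let $\hat A=\mu^{-1/2}L^{-1}(\sqrt\mu A)$, so that $\int\hat A\,\CL f\,dv=\Pi$ and $\int\hat A\,Pf\,dv=0$. The tensor $\hat A$ is symmetric, trace-free and $O(3)$-covariant. Its bounds are given in Lemma \ref{A-lem}. We set
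\begin{equation}\label{eta}
\eta=\int\hat A_{xz}v_xv_z\mu\,dv>0,\qquad G_1=-\hat A_{xz}\mu,\qquad\Ga=G-\mu-\eps aG_1.
\end{equation}
\end{itemize}

\subsection{Organization of the paper}
Section \ref{sec-hom} treats the homogeneous problem \eqref{G-eq}. Section \ref{sec-lin} gives the uniform estimate for the linearized problem \eqref{f-eq}. The two theorems are proved in Section \ref{sec-non}. Appendix \ref{app} contains the estimates on the collision operator.

\section{Homogeneous problem}\label{sec-hom}

\subsection{Caflisch's decomposition}
Both problems have the form
\begin{equation}\label{model}
\dot f+iv\cdot\xi f+\CT f+\frac1\eps\CL f=\frac1\eps H.
\end{equation}
Suppose that $|b|\le a\le2M_0$, and let $\chi$ be the cutoff of Lemma \ref{Q-lem}. We write $f=h+\sqrt\mu g$, where $h(0)=f(0)$, $g(0)=0$ and
\begin{align*}
\dot h+iv\cdot\xi h+\CT h+\frac1\eps(\nu-\chi\CK)h&=\frac1\eps H-\frac12(av_xv_z+b|v|^2)\sqrt\mu g,\\
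\dot g+iv\cdot\xi g+\CT g+\frac1\eps Lg&=\frac1\eps\mu^{-1/2}(1-\chi)\CK h.
\end{align*}
Put
\[
\ff=|g|_2+\|h\|,\qquad\fm=|g^\perp|_\nu+\|h\|_+.
\]
The moments of $f$ and of $\sqrt\mu g$ differ by $O(\|h\|)$. Therefore
\[
\|f\|\lesssim\ff\asymp|U|+|g^\perp|_2+\|h\|,\qquad\|f^\perp\|_+\lesssim\fm,\qquad\|f\|_+\lesssim\ff+\fm.
\]
The symmetric part of $\CT$ is bounded by $Ca$ for both $|\cdot|_2$ and $\|\cdot\|$, and $|\CT\FP g|_2\lesssim a|g|_2$. For small $\eps$, Lemma \ref{Q-lem} thus gives
\begin{align}
\frac d{dt}\|h\|^2+\frac1{2\eps}\|h\|_+^2&\le\frac C\eps\|H\|_-^2+C\eps a^2\ff^2,\label{h-es}\\
\frac d{dt}|g^\perp|_2^2+\frac c\eps|g^\perp|_\nu^2&\le-2\Re(iv\cdot\xi\FP g,g^\perp)+C\Big(a\ff+\frac{\|h\|}\eps\Big)|g^\perp|_2,\label{gp-es}\\
\frac d{dt}|g|_2^2+\frac c\eps|g^\perp|_\nu^2&\le C\Big(a\ff+\frac{\|h\|}\eps\Big)|g|_2.\label{g-es}
\end{align}

\subsection{Estimates on the mean flow}

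\begin{lemma}\label{mean-lem}
Let $\eps$ be small. Suppose that \eqref{ab} and \eqref{G-eq} hold on $[0,t_1]$, with $\|G(0)-\mu\|\le\eps$ and $\int_0^{t_1}\|S_0\|_-^2dt\le\eps^3$. Then on $[0,t_1]$,
\begin{gather}
\|\Ga\|\le C\eps,\qquad\int_0^{t_1}\big(\eps a^4+\eps^{-3}\|\Ga\|_+^2\big)dt\le C,\label{Ga-es}\\
T=(1+O(\eps))\Big(1+\frac{2\eta}3\eps M^2t\Big).\label{T-es}
\end{gather}
In particular,
\begin{equation}\label{a-es}
c\eps R(1+\eps t)^{-1/2}\le a\le2\eps R,\qquad|b|\le C\eps a.
\end{equation}
If the hypotheses hold for all $t_1$, then $\|\Ga(t)\|\to0$ as $t\to\infty$.
\end{lemma}

\begin{proof}
By continuity we may assume $a\le2M$ and $\|\Ga\|\le\eps^{1/2}$, since the conclusions improve both bounds. By \eqref{ab} and \eqref{eta},
\begin{equation}\label{b-es}
b=\frac\eta3\eps a^2+O(a\|\Ga\|).
\end{equation}
We have $\CT\mu=av_xv_z\mu+b(|v|^2-3)\mu$ and $\CL G_1=-v_xv_z\mu$. So $\Ga$ solves \eqref{model} with $\xi=0$ and
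\[
H=Q(G-\mu,G-\mu)+S_0-\eps b(|v|^2-3)\mu+\eps^2a(b-\CT)G_1.
\]
Hence $\|H\|_-\lesssim\eps^2a^2+\eps^{1/2}\|\Ga\|_++\|S_0\|_-$. Since $P\Ga=0$, we have $\ff+\|\Ga\|_+\lesssim\fm$. Let $\CE_0=|g^\perp|_2^2+\Lambda\|h\|^2\asymp\ff^2$ with a large constant $\Lambda$. Then \eqref{h-es} and \eqref{gp-es} give
\begin{equation}\label{E0}
\dot\CE_0+\frac c\eps\fm^2\le C\eps^3a^4+\frac C\eps\|S_0\|_-^2.
\end{equation}
By \eqref{ab} and \eqref{b-es}, $\frac d{dt}a^2+\frac\eta3\eps a^4\le C\eps^{-1}\|\Ga\|^2$. We multiply this by $C'\eps^2$ with $C'$ large, add it to \eqref{E0} and integrate. As $\|\Ga(0)\|\lesssim\eps$, this proves \eqref{Ga-es}.

Next, $a\|\Ga\|\le\eps^2a^2+\eps^{-2}\|\Ga\|^2$. Thus $b=\frac\eta3(1+O(\eps))\eps a^2+\varsigma$ with $\int|\varsigma|dt\lesssim\eps$, and
\[
\dot T=2bT=\frac{2\eta}3(1+O(\eps))\eps M^2+2\varsigma T.
\]
This gives \eqref{T-es}, and \eqref{a-es} follows. Finally, the right side of \eqref{E0} is integrable and $\CE_0\lesssim\fm^2$, which gives the last assertion.
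\end{proof}

\section{Linearized problem}\label{sec-lin}
In this section we assume the conclusions of Lemma \ref{mean-lem}. We fix $n\ne0$ and write $f=f_n$ and $S=S_n$. The only property of $S$ that we use is $PS=0$.

Let $\ka=(k^2+n_y^2)^{1/2}$. Put $(c_x,c_y)=(k,n_y)/\ka$ if $\ka>0$, and $(c_x,c_y)=(0,1)$ if $\ka=0$. We use the orthonormal frame
\[
\Fe_0=\frac\xi{|\xi|},\qquad\Fe_1=\frac{(-c_x\xi_z,-c_y\xi_z,\ka)}{|\xi|},\qquad\Fe_2=(-c_y,c_x,0),
\]
which satisfies $|\dot\Fe_i|\le a$. Write $u=d\,\Fe_0+r\,\Fe_1+u_2\Fe_2$. When $k=0$, $r$ is the roll and $u_2=-u_x$ is the streak. The potential vorticity and its weight are
\[
W=|\xi|r-iac_x\rho,\qquad\om=\Big(|k|+\frac{\si_1\eps|\xi|^3}a\Big)^{-1},\qquad K=\om|\xi|,
\]
where $\si_1>0$ is a small constant chosen below. Thus
\begin{equation}\label{K-es}
K\le|\xi|/|k|\ \text{ if }k\neq0,\qquad K\le\frac a{\si_1\eps|\xi|^2}\le\frac{2R}{\si_1|\xi|^2}.
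\end{equation}
The growth of acoustic waves is measured by the weight
\[
\fw=\big(1+\min\{\zeta_+,R^{1/3}\}^2\big)^{1/4},\quad\zeta=\vth-n_z/k,\quad\text{if }k\ne0,
\]
and we put $\fw=1$ if $k=0$. The decay rate and the corresponding weight are
\[
\fr=\eps+aR^{-1/3}\mathbf 1_{k\ne0},\qquad\se=\exp\Big(c_1\int_0^t\fr\,dt'\Big).
\]
With all time norms taken over $[0,t_1]$, define
\[
\|f\|_{\CX}=\Big\|\frac\se\fw\big(\|f\|+\om|W|\big)\Big\|_{L^\infty_t}+\Big\|\frac\se\fw\big(\fr^{1/2}\|f\|+\eps^{-1/2}\|f^\perp\|_+\big)\Big\|_{L^2_t}.
\]
Only one component of the source is amplified, namely $N=\Fe_1\cdot(\int\hat AS\,dv)\Fe_0$.

\begin{proposition}\label{lin-prop}
There are $\si_1,c_1>0$ such that the following holds for small $\eps$. Suppose that
\begin{equation}\label{N-dec}
N=N_1+i|\xi|^{-1}\dot D,
\end{equation}
where $D(t)$ is absolutely continuous, and $D=0$ if $k\ne0$. Put $\fs=\|S\|_-+K|N_1|+\eps|\xi|K|D|$. Then
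\[
\|f\|_{\CX}\lesssim\|f(0)\|+\om(0)|W(0)|+\|\se KD\|_{L^\infty_t}+\eps^{-1/2}\Big\|\frac\se\fw\,\fs\Big\|_{L^2_t}.
\]
\end{proposition}

\subsection{Macroscopic equations}
The conservation laws for \eqref{f-eq} read
\begin{equation}\label{cons}
\begin{aligned}
\dot\rho&=-i|\xi|d,\\
\dot u&=-i\xi p-i\Pi\xi-au_ze_x-bu,\\
\dot\theta&=-\tfrac23i|\xi|d-\tfrac23i\xi\cdot q-\tfrac23a\Pi_{xz}-2bp.
\end{aligned}
\end{equation}
Define
\[
\la=\frac d{dt}\log|\xi|=-\frac{ak\xi_z}{|\xi|^2},\qquad\beta_0=\frac{a|k|\ka}{|\xi|^2},\qquad j=u_2-\frac{iac_y\xi_z}{|\xi|^2}\rho.
\]
Note that $a|k|/|\xi|^2\le\beta_0$.

\begin{lemma}\label{mac-lem}
We have
\begin{align}
\dot d+bd&=\la d-i|\xi|p-\frac{2ak\ka}{|\xi|^2}r-i\Fe_0\cdot\Pi\xi,\label{d-eq}\\
\dot W+bW&=-i|\xi|\,\Fe_1\cdot\Pi\xi,\label{W-eq}\\
\dot j+bj&=\frac{an_y}{|\xi|^2}W-i\Fe_2\cdot\Pi\xi+O(\beta_0|\rho|).\label{j-eq}
\end{align}
\end{lemma}

\begin{proof}
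We have $\dot\xi=-ake_z$ and $u_z=(\xi_zd+\ka r)/|\xi|$. Since $\dot a=-ab$, it suffices to follow the terms that come from $\dot\xi$, from $-au_ze_x$ and from $\dot\rho$. Their contribution to $\frac d{dt}(\xi\cdot u)$ is $-2aku_z$, which gives \eqref{d-eq}. Their contribution to the derivative of $|\xi|r=\ka u_z-\xi_z(c_xu_x+c_yu_y)$ is
\[
ak(c_xu_x+c_yu_y)+ac_x\xi_zu_z=ac_x|\xi|d=iac_x\dot\rho.
\]
This gives \eqref{W-eq}. Their contribution to $\dot u_2$ is
\[
ac_yu_z=\frac{iac_y\xi_z}{|\xi|^2}\dot\rho+\frac{an_y}{|\xi|^2}(W+iac_x\rho).
\]
Since $|n_yc_x|\le|k|$ and $|\frac d{dt}(\xi_z/|\xi|^2)|\le\beta_0$, we obtain \eqref{j-eq}.
\end{proof}

\subsection{The kinetic potential vorticity}
We now close \eqref{W-eq}. Put
\[
Z=\Fe_1\cdot\Big(\int\hat Af\,dv\Big)\Fe_0=O(\|f^\perp\|),\qquad V=W-i\eps|\xi|^2Z-|\xi|D.
\]

\begin{lemma}\label{V-lem}
When $\eps|\xi|\le1$,
\begin{multline}\label{V-eq}
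\big|\dot V+(\eta\eps|\xi|^2+b)V\big|\\
\lesssim|\xi|^2\big\{\eps a|c_x|\|f\|+\eps|\xi|\|f^\perp\|+\|\Ga\|\|f\|+|N_1|+\eps|\xi||D|\big\}.
\end{multline}
\end{lemma}

\begin{proof}
Testing \eqref{f-eq} with $\eps\hat A$ gives
\begin{equation}\label{Pi-id}
\Pi=-\eps\frac d{dt}\int\hat Af\,dv+\int\hat A\big\{-i\eps v\cdot\xi f-\eps\CT f+\CB(\eps aG_1+\Ga,f)+S\big\}dv.
\end{equation}
We take the component $\Fe_1\cdot(\ \cdot\ )\Fe_0$ and write $f=Pf+f^\perp$. Recall that $a\lesssim|\xi|$. By Lemma \ref{A-lem}, the term with $\Ga$ is $O(\|\Ga\|\|f\|)$. The other terms containing $f^\perp$, including those due to the rotation of the frame, are $O(\eps|\xi|\|f^\perp\|)$.

By isotropy,
\[
\int\hat A\,v\cdot\xi\,Pf\,dv=\eta\big(\xi\otimes u+u\otimes\xi-\tfrac23\,\xi\cdot u\,I\big),
\]
and the relevant component is $\eta|\xi|r$.

It remains to consider $\eps\int\hat A\{-\CT Pf+a\CB(G_1,Pf)\}dv$. This is an $O(3)$-covariant bilinear function of $U$ and of the matrix $a\,e_x\otimes e_z+bI$, with values in the trace-free symmetric tensors. Covariance under $-I$ shows that $u$ does not contribute. The scalars $\rho$ and $\theta$ can only produce a multiple of $\eps a(e_x\otimes e_z+e_z\otimes e_x)$. The $x$-components of $\Fe_0$ and $\Fe_1$ are bounded by $|c_x|$. We conclude that
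\[
\Fe_1\cdot\Pi\Fe_0=-\eps\dot Z-i\eta\eps|\xi|r+N+O\big(\eps a|c_x|\|f\|+\eps|\xi|\|f^\perp\|+\|\Ga\|\|f\|\big).
\]
Insert this in \eqref{W-eq}, and use $|\xi|r=W+iac_x\rho$ and \eqref{N-dec}. Note that $|\xi|$ is constant when $D\neq0$. The remaining terms are bounded by
\[
C(\eps|\xi|^2+a)\,\eps|\xi|^2|Z|+C\eps|\xi|^3|D|,
\]
and this is bounded by the right side of \eqref{V-eq}.
\end{proof}

\subsection{Energy estimates}

\begin{proof}[Proof of Proposition \ref{lin-prop}]
The function $|\xi|^2$ is convex in $\vth$. So $[0,t_1]$ is the union of at most three intervals, on each of which either $\eps|\xi|\le1$ (low frequency) or $\eps|\xi|\ge1$ (high frequency). We decompose $f$ as in Section \ref{sec-hom}, with $H=\CB(G-\mu,f)+S$. Put $\fF=\ff+\om|V|$ at low frequency and $\fF=\ff$ at high frequency, and
\[
\fd=\min\{\eps|\xi|^2,\eps^{-1}\}\ge\eps,\qquad\phi=\fd/|\xi|\le1,\qquad\CD=\fd\,\fF^2+\eps^{-1}\fm^2.
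\]

\medskip\noindent\underline{\bf Step 1. Admissible errors.}
Let $\ell=(R|k|)^{1/3}$. Put $\beta_1=a|k|\ell/(\ell^2+\xi_z^2)$ if $k\neq0$ and $\beta_1=0$ if $k=0$, and set
\[
\beta=\beta_0+\beta_1+\eps a^4+\eps^{-3}\|\Ga\|_+^2.
\]
Since $|\dot\xi_z|=a|k|$, the integrals of $\beta_0$ and $\beta_1$ are at most $\pi$. By \eqref{Ga-es},
\begin{equation}\label{beta}
\int_0^{t_1}\beta\,dt\le C.
\end{equation}
We call a quantity \emph{admissible}, and denote it by $\adm$, if for every $\de>0$ it is bounded by $\de\CD+C_\de\beta\fF^2$ once $\eps$ is small in terms of $\de$. We claim that the following are admissible:
\begin{equation}\label{adm}
\begin{gathered}
\Big(\beta_0+\frac{a|k|}{|\xi|+\ell}+a\phi+\eps a^2+\frac{\|\Ga\|}\eps+|b|\Big)\fF^2,\\
a\,\fm\,\fF,\qquad\frac1\eps\|\CB(G-\mu,f)\|_-^2.
\end{gathered}
\end{equation}
First, Young's inequality gives
\begin{gather*}
\eps a^2\le\de\eps+C_\de\eps a^4,\qquad a\phi\le\de\fd+C_\de\eps a^2,\qquad\frac{\|\Ga\|}\eps\le\de\eps+C_\de\frac{\|\Ga\|^2}{\eps^3},\\
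a\,\fm\,\fF\le\de\eps^{-1}\fm^2+C_\de\eps a^2\fF^2.
\end{gather*}
The term $|b|$ is covered by \eqref{b-es}. For the last quantity in \eqref{adm}, use
\[
\|\CB(G-\mu,f)\|_-\lesssim(\eps a+\|\Ga\|_+)\ff+\eps\,\fm.
\]
Finally, consider $a|k|/(|\xi|+\ell)$ with $k\ne0$. At high frequency it is at most $a\le\de\fd$. At low frequency, fix a large $\Lambda$. If $|\xi|\le\Lambda\ell$, it is at most $(1+\Lambda^2)\beta_1$. Otherwise it is at most $2\eps\ell^3/|\xi|\le2\Lambda^{-3}\eps|\xi|^2$. This proves the claim.

The same distinction with $\Lambda=1$ gives $aR^{-1/3}\le a|k|/\ell\le2\beta_1+2\eps|\xi|^2$ for $k\ne0$. Hence
\begin{equation}\label{rate}
\fr\lesssim\fd+\beta.
\end{equation}

\medskip\noindent\underline{\bf Step 2. Macroscopic dissipation and high frequencies.}
Following \cite{Kaw}, let
\[
\CJ=-\Re\big\{i(\Pi\Fe_0)\cdot\bar u+i(q\cdot\Fe_0)\bar\theta+\tfrac13id\bar\rho\big\}.
\]
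Taking moments of \eqref{f-eq}, we find
\[
i\dot\Pi\Fe_0=|\xi|\big(u+\tfrac13d\,\Fe_0\big)+\cdots,\qquad i\dot q\cdot\Fe_0=\tfrac52|\xi|\theta+\cdots,
\]
where the dots are $O(|\xi|\fm+a\ff+\eps^{-1}(\fm+\|H\|_-))$. Together with \eqref{cons}, this gives
\begin{align*}
\dot\CJ\le{}&-|\xi|\big\{|u|^2+\tfrac52|\theta|^2+\tfrac13\Re(p\bar\rho)\big\}\\
&+C(|\xi|\fm+a\ff)\ff+\frac C\eps(\fm+\|H\|_-)|U|.
\end{align*}
The quadratic form in braces is positive definite. Since $|\dot\phi|\le a\phi$ and $\ff\lesssim|U|+\fm$, Young's inequality yields
\begin{equation}\label{J-es}
\frac d{dt}(\phi\CJ)+c\,\fd\,\ff^2\le\frac C\eps\big(\fm^2+\|S\|_-^2\big)+\adm.
\end{equation}
At high frequency we take $\CE=|g|_2^2+\si_2\phi\CJ+\Lambda_2\|h\|^2$, choosing first $\si_2$ small and then $\Lambda_2$ large. Then $\CE\asymp\fF^2$. Since $\fd=1/\eps$, the estimates \eqref{h-es}, \eqref{g-es} and \eqref{J-es} give
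\begin{equation}\label{high}
\dot\CE+c\CD\le C\beta\CE+C\eps^{-1}\fs^2.
\end{equation}

\medskip\noindent\underline{\bf Step 3. Low frequencies: the modified energy.}
Let $\tilde r=W/|\xi|$ and
\[
\sE=|\rho|^2+\tfrac32|\theta|^2+|d|^2+|\tilde r|^2+|j|^2.
\]
Since $|\tilde r-r|+|j-u_2|\le2a|\rho|/|\xi|$, we have $\sE\asymp|U|^2$. For the same reason, replacing $(\tilde r,j)$ by $(r,u_2)$ in the terms containing $\Pi\xi$ costs $O(a\fm\ff)$. Hence \eqref{cons} and Lemma \ref{mac-lem} give
\[
\frac12\dot\sE=\la|d|^2-\la|\tilde r|^2+\frac{an_y}{|\xi|^2}\Re(W\bar j)-\Re\,i\big(\Pi\xi\cdot\bar u+\xi\cdot q\,\bar\theta\big)+\adm.
\]
The second and third terms together are at most $2a\ka|\xi|^{-2}|W|\sE^{1/2}$. Moreover,
\[
(iv\cdot\xi\FP g,g^\perp)=i\big(\overline\Pi\xi\cdot u+\xi\cdot\bar q\,\theta\big)+O(|\xi|\|h\|\ff).
\]
So the fourth term cancels the first term on the right of \eqref{gp-es}, up to $O(|\xi|\|h\|\ff)$.

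Next we average $\la|d|^2$ over the acoustic oscillation. Let
\[
\CI=\frac35\frac{\la|\xi|}{|\xi|^2+\Lambda_1^2}\Re(id\bar p).
\]
Then $|\CI|\le C\Lambda_1^{-1}\sE$, and we fix $\Lambda_1$ so that $|\CI|\le\sE/4$. The coefficient in $\CI$ is bounded by $\min\{\beta_0,a/|\xi|\}$, and its derivative is $O(\beta_0)$. By \eqref{cons} and \eqref{d-eq},
\[
\frac d{dt}\Re(id\bar p)=-\frac53|\xi|\Big(|d|^2-\frac35|p|^2\Big)+O(a\ff^2+|\xi|\fm\ff).
\]
Since $|\la|\Lambda_1^2/(|\xi|^2+\Lambda_1^2)\lesssim\beta_0$, it follows that
\[
2\la|d|^2+\dot\CI=\la\big(|d|^2+\tfrac35|p|^2\big)+\adm\le\la_+\sE+\adm.
\]
Here we used $\frac35|p|^2\le|\rho|^2+\frac32|\theta|^2$.

Now put
\[
\CE_1=\sE+\CI+|g^\perp|_2^2+\si_2\phi\CJ+\Lambda_2\|h\|^2.
\]
For small $\si_2$ we have $\CE_1\asymp\ff^2$, and the term $C\si_2\eps^{-1}|g^\perp|_\nu^2$ from \eqref{J-es} is absorbed by \eqref{gp-es}. For large $\Lambda_2$, the terms $|\xi|\|h\|\ff$ and $\eps^{-1}\|h\||g^\perp|_2$ are absorbed by Young's inequality and \eqref{h-es}. Also $\la_+\sE\le\la_+\CE_1+\adm$, because $\la_+(|\CI|+\phi|\CJ|)\lesssim(\beta_0+a\phi)\ff^2$. We obtain
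\begin{equation}\label{E1}
\dot\CE_1+c\Big(\eps|\xi|^2\ff^2+\frac{\fm^2}\eps\Big)\le\la_+\CE_1+\frac{4a\ka}{|\xi|^2}|W|\sE^{1/2}+\frac C\eps\|S\|_-^2+\adm,
\end{equation}
where $c$ does not depend on $\si_1$.

\medskip\noindent\underline{\bf Step 4. Low frequencies: closing the loop.}
We have $|\dot\om|/\om\le3\si_1\eps|\xi|^2+|b|$. By \eqref{K-es}, with constants depending on $\si_1$,
\[
\om\,\eps|\xi|^3\lesssim a,\qquad\om|\xi|^2\|\Ga\|\lesssim\frac{\|\Ga\|}\eps.
\]
If $k=0$, then $c_x=0$. If $k\ne0$, then
\[
\om|\xi|^2\eps a|c_x|\lesssim\min\Big\{\eps a|\xi|^2,\frac{a|k|}{|\xi|}\Big\}\lesssim\frac{a|k|}{|\xi|+\ell},
\]
because $\eps\ell^3=M|k|$. So the first three terms in \eqref{V-eq}, multiplied by $\om^2|V|$, are admissible. The last two contribute at most $C|\xi|\,\fs\,\om|V|$. For $\si_1\le\eta/12$ we deduce
\begin{equation}\label{V-es}
\frac d{dt}|\om V|^2+\eta\eps|\xi|^2|\om V|^2\le\frac C\eps\fs^2+\adm.
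\end{equation}
The definitions of $\om$, $V$ and $\fs$ give
\[
\frac{a\ka}{|\xi|^2}|W|\le(\beta_0+\si_1\eps|\xi|^2)\,\om|V|+Ca\,\fm+\si_1|\xi|\,\fs.
\]
Hence the second term on the right of \eqref{E1} is at most
\[
C\si_1\big(\eps|\xi|^2\fF^2+\eps^{-1}\fs^2\big)+\adm,
\]
with $C$ independent of $\si_1$. We fix $\si_1$ small, add \eqref{E1} and \eqref{V-es}, and only then absorb the admissible terms. With $\CE=\CE_1+|\om V|^2\asymp\fF^2$, this gives
\begin{equation}\label{low}
\dot\CE+c\CD\le(\la_++C\beta)\CE+C\eps^{-1}\fs^2.
\end{equation}

\medskip\noindent\underline{\bf Step 5. Integration in time.}
If $k=0$ then $\la=0$. If $k\ne0$ then $\la=ak^2\zeta/(\ka^2+k^2\zeta^2)$. For $0<\zeta<R^{1/3}$ this is at most $a\zeta/(1+\zeta^2)=2\dot\fw/\fw$. For $\zeta\ge R^{1/3}$ we have $|\xi|\ge\ell$, so $\la\le2a|k|/(|\xi|+\ell)$ and $\la\CE$ is admissible. By \eqref{high} and \eqref{low}, on each interval
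\[
\dot\CE+c\CD\le(2\dot\fw/\fw+C\beta)\CE+C\eps^{-1}\fs^2.
\]
Multiply by $\se^2\fw^{-2}\exp(-(C+1)\int_0^t\beta)$ and integrate. By \eqref{rate}, the derivative of $\se^2$ is absorbed if $c_1$ is small, and a term $c\,\fr\,\CE$ remains on the left. By \eqref{beta}, the exponential factor is bounded below.

If $\eps|\xi|=1$ and $k\ne0$, then $\om|V|\lesssim\ff$. So the two functionals are equivalent at the at most two switching times. Finally, $\om|W|\lesssim\fF+K|D|$ at all times, and $\fF(0)\lesssim\|f(0)\|+\om|W|(0)+K|D|(0)$. The proposition follows.
\end{proof}

\section{Nonlinear problem}\label{sec-non}

\begin{proof}[Proof of Theorem \ref{main}]
We divide the proof into six steps.

\medskip\noindent\underline{\bf Step 1. Local existence and the a priori assumption.}
We work with solutions whose Fourier coefficients $F_n$ are continuous in time for the norm $\|\cdot\|$ and satisfy, on bounded time intervals,
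\begin{equation}\label{class}
\sum_n\lag n\rag^4\Big\{\big\|\|F_n\|\big\|_{L^\infty_t}+\eps^{-1/2}\big\|\|F_n\|_+\big\|_{L^2_t}\Big\}<\infty.
\end{equation}
To solve locally from a given time, we freeze the unit of velocity at that time. This gives \eqref{F-eq} with constant $a\le2M_0$ and $b=0$. The modes of $F-\mu$ then solve \eqref{model}, where $H$ is the corresponding mode of $Q(F-\mu,F-\mu)-\eps\CT\mu$. By Lemma \ref{Q-lem}, solutions of \eqref{model} satisfy
\[
\frac d{dt}\|f\|^2+\frac1{2\eps}\|f\|_+^2\le\frac C\eps\big(\|f\|^2+\|H\|_-^2\big).
\]
Together with \eqref{Q-es}, this yields a contraction in the norm \eqref{class} on a time interval of length $\eps$, provided $\eps$ and the initial value of $\|F-\mu\|_{\CA^4}$ are below a fixed constant. So there is a unique local solution, and it can be continued as long as $\|F-\mu\|_{\CA^4}\le C\eps$ and $a\le2M$.

For $k=0$, let $\fz_n=\min\{|n|^2,R\}$. On $[0,t_1]$ define
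\[
\CN_0=\sum_{k=0,\,n\ne0}\fz_n|n|^4\|f_n\|_\CX,\qquad\CN_{\ne}=\sum_{k\ne0}|n|^4\|f_n\|_\CX,\qquad\CN=\CN_0+R^{1/2}\CN_{\ne}.
\]
These are finite and continuous in $t_1$. We make the a priori assumption
\begin{equation}\label{apa}
\CN\le c_2\eps,
\end{equation}
where $c_2$ is a small constant. By \eqref{K-es},
\begin{equation}\label{K2}
K_n\lesssim\min\{|\xi|,R^{1/3}\}\ \text{ if }k\ne0,\qquad\fz_n(1+K_n)\lesssim R\ \text{ if }k=0.
\end{equation}
Hence the initial terms in Proposition \ref{lin-prop} contribute at most $C\de_{\ne}$ to $\CN_{\ne}$ and at most $C\de_0$ to $\CN_0$. In particular \eqref{apa} holds initially if $c_0\ll c_2$.

\medskip\noindent\underline{\bf Step 2. Bilinear estimates.}
Let $n=n'+n''$ with $n',n''\ne0$. Then $|n|\le2|n'||n''|$ and
\[
\se_n\le e^{-c_1\eps t}\se_{n'}\se_{n''}.
\]
If both modes have $k=0$, we also have $\fz_n\le4\fz_{n'}\fz_{n''}$. By \eqref{Q-es},
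\begin{equation}\label{Q2}
\|Q(f,g)\|_-\lesssim\|f\|\|g\|+\|f^\perp\|_+\|g\|+\|f\|\|g^\perp\|_+.
\end{equation}
We put one factor in $L^\infty_t$ and the other in $L^2_t$. Since $\fr\ge\eps$,
\begin{equation}\label{bil}
\Big\|\frac{\se_n}{\fw_{n'}\fw_{n''}}\|Q(f_{n'},f_{n''})\|_-\Big\|_{L^2_t}\lesssim\eps^{-1/2}\|f_{n'}\|_\CX\|f_{n''}\|_\CX.
\end{equation}
As $\fw\le2R^{1/6}$, this gives $\int_0^{t_1}\|S_0\|_-^2dt\le C\eps^{-1}\CN^4\le\eps^3$. So Lemma \ref{mean-lem} and Proposition \ref{lin-prop} apply.

If at least one of the two modes has $k\ne0$, then \eqref{bil} holds \emph{with an additional factor $R^{-1/3}$ on the right}. Indeed, for that mode \eqref{a-es} gives $\fr\gtrsim\eps R^{2/3}(1+\eps t)^{-1/2}$, and the spare factor $e^{-c_1\eps t}$ absorbs the power of $1+\eps t$. This handles the first term in \eqref{Q2}. The other two terms gain a factor $\eps\lesssim R^{-1}$.

\medskip\noindent\underline{\bf Step 3. The modes with $k\ne0$.}
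Here we take $N_1=N$, so that $\fs_n\lesssim R^{1/3}\|S_n\|_-$ by \eqref{K2}. Suppose that $n'$ has zero first component. Since $\fw^2$ is a $1$-Lipschitz function of $\min\{\zeta_+,R^{1/3}\}$,
\[
\fw_{n''}^2\le\fw_n^2+\min\{|n'|,R^{1/3}\},\qquad\text{hence}\qquad\fw_{n'}\fw_{n''}\le2\fz_{n'}\fw_n.
\]
If both modes have $k\ne0$, we use $\fw_{n'}\fw_{n''}\lesssim R^{1/3}\fw_n$. Proposition \ref{lin-prop} and the improved form of \eqref{bil} give
\begin{equation}\label{Nne}
\CN_{\ne}\lesssim\de_{\ne}+\eps^{-1}\big(\CN_0+R^{1/3}\CN_{\ne}\big)\CN_{\ne}.
\end{equation}

\medskip\noindent\underline{\bf Step 4. The modes with $k=0$.}
In this step all sums run over $n\ne0$ with $k=0$. By Step 2,
\begin{equation}\label{S0}
\eps^{-1/2}\sum\fz_n|n|^4\big\|\se_n\|S_n\|_-\big\|_{L^2_t}\lesssim\eps^{-1}\big(\CN_0^2+R\CN_{\ne}^2\big).
\end{equation}
The component $N$ carries the weight $\fz_nK_n\lesssim R$, so it needs a better bound. We claim that there is a decomposition \eqref{N-dec} such that
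\begin{gather}
\sum|n|^4\|\se_nN_{1,n}\|_{L^2_t}\lesssim\eps^{-1/2}\big(R^{-1}\CN_0^2+\CN_{\ne}^2\big),\label{N1}\\
\sum|n|^4\Big\{\|\se_nD_n\|_{L^\infty_t}+\eps^{1/2}|n|\|\se_nD_n\|_{L^2_t}\Big\}\lesssim\CN_0^2.\label{D}
\end{gather}

We put into $N_1$ all products of two modes with $k\ne0$, and all products containing a factor $f^\perp$. By Step 2 these satisfy \eqref{N1}. What remains is $Q(P\bar f,P\bar f)$ with $\bar f=F^0-G$. Since $Q$ vanishes on Maxwellians, expanding a Maxwellian to second order gives $2Q(P\bar f,P\bar f)=\CL((P\bar f)^2/\mu)$. Hence
\[
\int\hat A\,Q(P\bar f,P\bar f)\,dv=u^0\otimes u^0-\tfrac13|u^0|^2I.
\]
For $k=0$, the vectors $\Fe_0$ and $\Fe_1$ are orthogonal to each other and to $e_x$. So only $(0,u_y^0,u_z^0)$ contributes to $N$. We write this field as $u^a+u^b$, where
\[
u^a=\sum_{|n|^2\le R}d_n\Fe_0\,e^{in\cdot(X,y,z)},\qquad p^a=\sum_{|n|^2\le R}p_n\,e^{in\cdot(X,y,z)}.
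\]
If $|n|^2\le R$, then $u^b_n=r_n\Fe_1$, $K_n|r_n|=\om_n|W_n|$, and $K_n\gtrsim(1+\eps t)^{-1/2}R/\fz_n$ by \eqref{a-es}. If $|n|^2>R$, then $\fz_n=R$. In both cases
\[
|u_n^b|\lesssim R^{-1}(1+\eps t)^{1/2}\fz_n\big(\|f_n\|+\om_n|W_n|\big).
\]
So the products containing $u^b$ also satisfy \eqref{N1}, and we put them into $N_1$.

We are left with $N^a_n=\Fe_1\cdot(u^a\otimes u^a)_n\Fe_0$. The field $u^a$ is a gradient, so $u^a\cdot\na u^a$ is a gradient too. Since $\Fe_1\perp n$,
\[
i|n|N_n^a=\Fe_1\cdot(u^a\,\na\cdot u^a)_n.
\]
By \eqref{cons} and \eqref{d-eq} with $k=0$,
\[
\pa_tp^a=-\tfrac53\na\cdot u^a+Y,\qquad\pa_tu^a=-\na p^a+Y',
\]
where $|Y_n|+|Y_n'|\lesssim\fz_n(\|f_n^\perp\|+\eps\|f_n\|)$. Here we used $|n|\le\fz_n$ for $|n|^2\le R$. Define $D_n=\frac35\Fe_1\cdot(p^au^a)_n$. Since $p^a\na p^a$ is a gradient,
\[
N_n^a=\frac i{|n|}\dot D_n-\frac{3i}{5|n|}\Fe_1\cdot(Yu^a+p^aY')_n.
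\]
The last term contributes at most $C\eps^{1/2}\CN_0^2\lesssim\eps^{-1/2}R^{-1}\CN_0^2$ to \eqref{N1}, and we put it into $N_1$. The bound \eqref{D} follows as in Step 2, because $|n|\le2\fz_{n'}\fz_{n''}$ for the modes that occur in $p^a$ and $u^a$. This proves the claim.

Proposition \ref{lin-prop}, together with \eqref{K2} and \eqref{S0}--\eqref{D}, now gives
\begin{equation}\label{N0}
\CN_0\lesssim\de_0+\eps^{-1}\big(\CN_0^2+R\CN_{\ne}^2\big).
\end{equation}

\medskip\noindent\underline{\bf Step 5. Global existence and decay.}
For small $c_2$, \eqref{apa}, \eqref{Nne} and \eqref{N0} imply
\begin{equation}\label{final}
\CN_{\ne}\le C\de_{\ne},\qquad\CN_0\le C(\de_0+\eps^{-1}R\de_{\ne}^2).
\end{equation}
Since $MR^{-1}=\eps$, \eqref{small} gives $\CN\le Cc_0\eps$. This improves \eqref{apa} when $c_0$ is small. Moreover $\|F-\mu\|_{\CA^4}\le C\eps$ and $a\le2M$. So the solution exists for all $t$, and \eqref{final} holds with $t_1=\infty$.

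Integrating $d\tau=T^{-1/2}dt$ with the help of \eqref{T-es} gives \eqref{heat}, and shows that $\tau\to\infty$ as $t\to\infty$. The assertions on $G$ follow from Lemma \ref{mean-lem}. Since $\eps t\ge\eps\tau/2=\vth/(2R)$, we obtain \eqref{streak}. For $k\ne0$,
\[
\se_n=\exp\big(c_1\eps t+c_1R^{-1/3}\vth\big),\qquad\fw_n\lesssim|n|^{1/2}\lag\vth\rag^{1/2},
\]
which gives \eqref{ed}.

The $n$-th Fourier coefficient of $(\mathbb Pu)_z$ is $\ka r/|\xi|$. We have $k^2\lag\vth\rag/|n|\lesssim|\xi|\lesssim|n|\lag\vth\rag$. Therefore
\begin{align*}
\frac{\ka|r|}{|\xi|}&\le\frac\ka{|\xi|^2}(|W|+a|\rho|)\lesssim\Big(\frac{\ka|k|}{|\xi|^2}+\frac{\eps\ka|\xi|}a\Big)\frac{\fw_n}{\se_n}\|f_n\|_\CX\\
&\lesssim|n|^4\lag\vth\rag^{-3/2}\big\{1+R^{-1}\lag\vth\rag^3(1+\eps t)^{1/2}\big\}\se_n^{-1}\|f_n\|_\CX.
\end{align*}
The factor in braces is at most $C\se_n^{1/2}$. Summing over $n$ proves \eqref{invd}.

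\medskip\noindent\underline{\bf Step 6. Non-negativity.}
Write $F=F_+-F_-$. Then $-Q^+(F,F)\le Q^+(F_+,F_-)+Q^+(F_-,F_+)$. Since collisions conserve energy,
\begin{align*}
-\int\mathbf 1_{F<0}\,Q(F,F)\lag v\rag^2dv&\le\iint|v-v_*|F_-(v)\big\{F_+(v_*)\lag v_*\rag^2+F_-(v_*)\lag v\rag^2\big\}dv\,dv_*\\
&\le C\int|F|\lag v\rag^3dv\int F_-\lag v\rag^2dv.
\end{align*}
The first integral in the last line is uniformly bounded. By \eqref{F-eq}, the quantity $\int_{\T^3\times\R^3}F_-\lag v\rag^2$ satisfies a linear Gronwall inequality. It vanishes at $t=0$, so $F\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lift}]
The datum satisfies \eqref{norm}, with $\de_{\ne}=0$ and $\de_0\lesssim R\de$. So Theorem \ref{main} applies and $\CN\lesssim R\de\le c_0\eps$. This gives the upper bound.

Take $n=(0,1,0)$. Then $|\xi|=1$, $c_x=0$, $W=u_z$, $j=-u_x$, and $V(0)=\de/2+O(\eps\de)$. We work on $[0,s_*/\eps]$, where $s_*\in(0,1)$ is a small constant. On this interval $a\asymp M$ and $|b|+\|\Ga\|\lesssim\eps$. By \eqref{Ga-es}, \eqref{N1} and \eqref{D}, the $L^2_t$ norm of the right side of \eqref{V-eq} is at most
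\[
C\eps^{3/2}\CN+C\eps^{-1/2}R^{-1}\CN^2\lesssim\eps^{1/2}\de.
\]
Hence $|V(t)-V(0)|\lesssim s_*^{1/2}\de$, and we fix $s_*$ so that $\Re V\ge\de/4$ on the interval. Moreover,
\[
\int_0^{s_*/\eps}|W-V|\,dt\lesssim\eps\CN+\eps^{-1}\CN^2\lesssim(\eps+c_0)\frac\de\eps.
\]
For small $\eps_0$ and $c_0$ we conclude that $\Re\int_0^{s_*/\eps}aW\,dt\ge cR\de$.

On the other hand, \eqref{j-eq} reads $aW=\dot j+bj+i\Fe_2\cdot\Pi\xi$. We integrate it and use \eqref{Pi-id} and \eqref{S0}. This gives
\[
\Big|\int_0^{s_*/\eps}aW\,dt\Big|\lesssim\sup_t\|f_n\|+\int_0^{s_*/\eps}\|S_n\|_-\,dt\lesssim\sup_t\|f_n\|+c_0R\de.
\]
The lower bound follows when $c_0$ is small.
\end{proof}

\appendix
\section{Estimates}\label{app}

Bounds of the following type are known, see \cite{GMM,DL2}. We include a short proof.

\begin{lemma}\label{Q-lem}
There is $m_0$ such that for every $m\ge m_0$,
\begin{equation}\label{Q-es}
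\|Q^\pm(f,g)\|_-\le C\big(\|f\|\|g\|_++\|f\|_+\|g\|\big).
\end{equation}
Moreover, if $\chi=\mathbf 1_{|v|\ge\varrho}$ with $\varrho$ large, then
\begin{equation}\label{K-small}
\|\chi\CK f\|_-\le\tfrac12\|f\|_+,\qquad|\mu^{-1/2}(1-\chi)\CK f|_2\le C\|f\|.
\end{equation}
\end{lemma}

\begin{proof}
Let $\gamma=|v'-v_*|/|v-v_*|$. Under $d\si/4\pi$, it has the law $2\gamma\,d\gamma$ on $(0,1)$. For fixed $\gamma$ and $v_*$, the vector $v'-v_*$ is obtained from $v-v_*$ by a dilation of ratio $\gamma$ and a rotation through a fixed angle with uniformly distributed azimuth. So the integral in $v$ of the azimuthal average of $|\psi(v')|^2$ equals $\gamma^{-3}|\psi|_2^2$. By the Cauchy--Schwarz inequality, for $s\ge0$,
\begin{equation}\label{young}
\int\gamma^s|f(v_*)g(v)\psi(v')|\frac{d\si}{4\pi}\,dv\,dv_*\le\frac2{s+1/2}\|f\|_{L^1}|g|_2|\psi|_2.
\end{equation}
We have $\lag v'\rag^{m-1/2}|v-v_*|\lesssim\lag v\rag^{m+1/2}+\lag v_*\rag^{m+1/2}$, and $v'$ is symmetric in $v$ and $v_*$. So \eqref{young} with $s=0$ gives \eqref{Q-es} for $Q^+$, by duality. The bound for $Q^-$ is immediate. This argument works for all $m>5/2$. Applied with $m-1$, it gives the second bound in \eqref{K-small}.

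For the first bound, note that $\CK f=2Q^+(\mu,f)-Q^-(f,\mu)$. The last term is negligible for large $\varrho$. Let $s=m-\frac12$. We have $\lag v'\rag\le\gamma\lag v\rag+3\lag v_*\rag$, and $\lag v\rag\lag v_*\rag\ge\varrho$ when $|v'|\ge\varrho$. For such $v'$ it follows that
\[
\lag v'\rag^s|v-v_*|\le\lag v\rag^{s+1}\big(\gamma^s+C_m\varrho^{-1}\lag v_*\rag^{s+2}\big).
\]
By \eqref{young}, $\|\chi Q^+(\mu,f)\|_-\le(C_*/m+C_m/\varrho)\|f\|_+$, where $C_*$ is an absolute constant. We choose $m_0$ large, and then $\varrho$ large.
\end{proof}

Throughout the paper, $m$ is any fixed number with $m\ge m_0+2$.

\begin{lemma}\label{A-lem}
We have $\lag v\rag^{-m_0}(|\hat A|+|\na\hat A|)\in L^2$. Consequently, if $|b|\le a$,
\begin{gather*}
\int\lag v\rag|\hat Af|\,dv\lesssim\|f\|_-,\qquad\Big|\int\hat A\,\CT f\,dv\Big|\lesssim a\|f\|,\\
\Big|\int\hat A\,Q(f,g)\,dv\Big|\lesssim\|f\|\|g\|,\qquad\|G_1\|_+\lesssim1,\qquad\|\CT G_1\|\lesssim a.
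\end{gather*}
\end{lemma}

\begin{proof}
Let $\CL^*=\nu-\CK^*$ be the adjoint of $\CL$ with respect to Lebesgue measure, so that $\CL^*\hat A=A$. Put $\|\psi\|^*_\pm=|\nu^{\pm1/2}\lag v\rag^{-m_0}\psi|_2$. By Lemma \ref{Q-lem} with $m=m_0$ and duality, $\nu^{-1}\CK^*\chi$ has norm at most $\frac12$ for $\|\cdot\|_+^*$. For large $\varrho$ the same holds in the larger space $L^2(\nu\mu\,dv)$, because $\nu-L$ is compact. For $\psi\in L^2(\nu\mu\,dv)$ we write
\[
(\nu-\CK^*\chi)\psi=\CL^*\psi+\CK^*(1-\chi)\psi.
\]
The Neumann series converges in both spaces, and so
\begin{equation}\label{reg}
\|\psi\|^*_+\lesssim\|\CL^*\psi\|_-^*+\|\psi\|_{L^2(\mu\,dv)}.
\end{equation}
In particular $\|\hat A\|_+^*<\infty$.

Let a superscript $w$ denote translation by $w\in\R^3$, $|w|\le1$. The operator $Q$ commutes with translations. Hence $\psi=\hat A^w-\hat A$ satisfies
\[
\int f\,\CL^*\psi\,dv=\int f(A^w-A)\,dv+\int\hat A^w\,\CB(\mu^w-\mu,f)\,dv.
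\]
By \eqref{Q-es} with $m=m_0$, we get $\|\CL^*\psi\|_-^*\lesssim|w|$. The moments of $\psi\mu$ are $O(|w|)$, so the coercivity of $L$ gives $\|\psi\|_{L^2(\mu\,dv)}\lesssim|w|$. Now \eqref{reg} bounds the difference quotients of $\hat A$, and $\|\na\hat A\|_+^*<\infty$. The stated bounds follow from the Cauchy--Schwarz inequality and \eqref{Q-es} with $m=m_0$.
\end{proof}

\end{document}
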